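\documentclass[leqno,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\title[The Jacobi heat maximal operator]
{A dimension-free weak type $(1,1)$ estimate\\ for the Jacobi heat maximal operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\def\R{\mathbb R}
\def\PP{\mathbf P}
\def\QQ{\mathbf Q}
\def\EE{\mathbf E}
\def\cL{\mathcal L}
\def\cF{\mathcal F}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\def\cN{\mathcal N}
\def\cW{\mathcal W}
\def\cE{\mathcal E}
\def\ab{\alpha,\beta}
\def\vt{\vartheta}

\begin{document}

\begin{abstract}
We prove that the maximal operator of the $d$-dimensional Jacobi heat semigroup is of weak type
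$(1,1)$ with an absolute constant, which depends neither on $d$ nor on the type parameters
$\ab\in[-1/2,\infty)^d$. As a consequence, the Jacobi semigroup in infinitely many variables
converges almost everywhere on $L^1$. The estimate passes to the Laguerre and Hermite semigroups.
The proof uses no kernel bounds. It rests on the semiconvexity of the logarithm of the
heat kernel and on random rotations of the Jacobi diffusion.
\end{abstract}

\maketitle

\section{Introduction}

For $d\ge1$ and $\ab\in(-1,\infty)^d$, the Jacobi operator
$$
J^{\ab}=-\sum_{i=1}^d\Big((1-x_i^2)\partial_i^2+\big[\beta_i-\alpha_i-(\alpha_i+\beta_i+2)x_i\big]\partial_i\Big)
$$
is symmetric with respect to the measure
$d\varrho_{\ab}=\prod_i(1-x_i)^{\alpha_i}(1+x_i)^{\beta_i}\,dx$ in $[-1,1]^d$.
We study the heat semigroup $T_t^{\ab}=\exp(-tJ^{\ab})$ and its maximal operator
$$
T_*^{\ab}f=\sup_{t>0}\big|T_t^{\ab}f\big|.
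$$
Nowak and Sj\"ogren \cite[Theorem 5.1]{NS} deduced from their kernel estimates that $T_*^{\ab}$ is
of weak type $(1,1)$ if $\ab\in[-1/2,\infty)^d$, with a constant depending on $d$, $\alpha$ and $\beta$.
We show that none of these dependences is real.

\begin{bigthm}\label{thm:main}
There is an absolute constant $C$ such that
$$
\varrho_{\ab}\big\{T_*^{\ab}f>\lambda\big\}\le\frac C\lambda\,\|f\|_{L^1(d\varrho_{\ab})}
$$
for all $d\ge1$, $\ab\in[-1/2,\infty)^d$, $f\in L^1(d\varrho_{\ab})$ and $\lambda>0$.
\end{bigthm}

The restriction on $\alpha$ and $\beta$ is the same as in \cite{NS}. Our argument needs it, and we do not know
what happens below $-1/2$. We make no attempt to obtain a reasonable value of $C$.

For $p>1$, Stein's maximal theorem \cite[Chapter 3]{St} gives universal $L^p$ bounds for all symmetric
diffusion semigroups. At $p=1$ there is no general theory of this kind, and Ornstein \cite{Or} showed that the
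powers of a self-adjoint Markov operator may diverge on $L^1$. The classical semigroups have therefore been
treated individually, by means of their kernels. The Hermite and Laguerre cases are due to Muckenhoupt
\cite{Mu} for $d=1$, and to Sj\"ogren \cite{Sj} and Dinger \cite{Di} for general $d$; for mixed products see
\cite{No}. The constants produced by these arguments grow with $d$.

The dependence on the dimension has mainly been studied for the heat semigroup in $\R^d$, which is
essentially the case $\alpha_i=\beta_i=-1/2$. The method of Stein and Str\"omberg \cite{SS} gives a bound
$O(\sqrt d)$. Spector and Stockdale \cite{SpS} recently reached $O(\log d)$, and a bound of order
$\log\log d$ appears in the preprint \cite{LD}. For general Jacobi parameters, we know of no earlier weak type
estimate of $T_*^{\ab}$ that is uniform in $d$ or in $\ab$. Because of its uniformity in the parameters,
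Theorem \ref{thm:main} contains the Laguerre, Hermite and Euclidean settings as limiting cases.

The proof is a bootstrap. We let $K$ be the best constant in a local version of the inequality, and
follow the Jacobi diffusion together with a shrinking random dyadic interval of times. Both are tilted by the
energy of the solution. If the energy seen along this process fluctuates little, the solution cannot
creep up to the level $\lambda$. Suppose instead that it fluctuates for a long time, while the local inequality stays nearly
extremal. Then a small random rotation of the path raises the energy to a level which is visited only rarely.
Together, these facts give $K\le K/2+C$.

The idea of perturbing the drift of a tilted diffusion, and using semiconvexity to see that its density goes
up, is that of Eldan and Lee \cite{EL} and Lehec \cite{Le}, who worked in Gauss space. Our
semiconvexity lemma is a Jacobi version of Hamilton's matrix Harnack inequality \cite{Ha}. Tilting a
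tree along one branch is the spine method of \cite{LPP}.

Section \ref{sec:prel} describes the diffusion and a lift of it on which rotations act.
In Section \ref{sec:prep} we construct the rotated paths and define the local energy.
Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and Section \ref{sec:cons} contains its consequences.

All constants $C,c,c_1,\ldots$ are positive and absolute, and so are those implicit in $\lesssim$ and $\simeq$.
From now on $\ab\in[-1/2,\infty)^d$.

\section{Preliminaries}\label{sec:prel}

\subsection*{The Jacobi diffusion}
We substitute $x_i=\cos2\vt_i$, $\vt\in[0,\pi/2]^d$. The normalized measure $\varrho_{\ab}$ becomes a probability
measure $\mu$, and $-2J^{\ab}$ becomes
$$
\cL=\frac12\sum_i\Big(\partial_i^2+\big[(2\alpha_i+1)\cot\vt_i-(2\beta_i+1)\tan\vt_i\big]\partial_i\Big).
$$
Put $P_t=e^{t\cL}$. The spectral gap of $\cL$ is at least $2$. Gradients are taken in $\vt$, but
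\emph{smooth} and \emph{polynomial} refer to the variables $\cos 2\vt_i\in[-1,1]$. Let
$$
\Gamma(F)=\sum_{i,j}(\partial_i\partial_jF)^2+
\sum_i\Big(\frac{2\alpha_i+1}{\sin^2\vt_i}+\frac{2\beta_i+1}{\cos^2\vt_i}\Big)(\partial_iF)^2.
$$
This quadratic form is nonnegative, and for smooth $F$
\begin{equation}\label{bochner}
(\cL-\partial_\rho)|\nabla P_\rho F|^2=\Gamma(P_\rho F),\qquad
\big|\nabla|\nabla F|^2\big|^2\le4|\nabla F|^2\,\Gamma(F).
\end{equation}
The usual consequences, see \cite[Section 4.7]{BGL}, are
\begin{equation}\label{grad}
|\nabla P_\rho F|^2\le P_\rho|\nabla F|^2,\qquad P_\rho F^2-(P_\rho F)^2\le\rho\,P_\rho|\nabla F|^2 .
\end{equation}
We denote by $X=(X_s)$ the $\cL$-diffusion and by $B$ its driving Brownian motion. Thus
$dF(X)=\langle\nabla F,dB\rangle+\cL F\,ds$.

\subsection*{The lifted diffusion}
The coordinates of $X$ are lifted independently, so let $d=1$ for the moment. Write
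$2\alpha+2=k_1+e_1$ and $2\beta+2=k_2+e_2$, with integers $k_j\ge1$ and $e_j\in[0,1)$, and put $k=k_1+k_2$.
Consider the points
$$
\xi=(\xi',\xi'')\in\R^{k_1}\times\R^{k_2},\qquad y_1,y_2\ge0,\qquad|\xi|^2+y_1+y_2=1,
$$
where $y_j=0$ if $e_j=0$. Let $\widetilde X$ be the diffusion with generator
$$
\frac12\Big(\Delta_\xi+\sum_j\big(4y_j\partial_{y_j}^2+2e_j\partial_{y_j}\big)-\mathfrak e(\mathfrak e+2\alpha+2\beta+2)\Big),
\qquad \mathfrak e=\xi\cdot\nabla_\xi+2\sum_jy_j\partial_{y_j}.
$$
For $e_1=e_2=0$, this is Brownian motion on a sphere. In general, $(|\xi|^2,y_1,y_2)$ is a Wright--Fisher
diffusion, and $\xi/|\xi|$ is an independent spherical Brownian motion run with the clock $\int|\xi|^{-2}ds$.
So the tangential noise of $\xi$ is a standard Brownian motion $B^\perp$ in $\xi^\perp$, and $\widetilde X$ is
invariant under rotations of $\xi$. The angle $\vt$ given by $\sin^2\vt=|\xi'|^2+y_1$ is the $\cL$-diffusion $X$.

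The process $\widetilde X$ is reversible with respect to the law of the normalized triple formed by a Gaussian vector and
two independent $\chi^2$ variables. Under this law, the ratios $|\xi'|^2/\sin^2\vt$ and $|\xi''|^2/\cos^2\vt$ are independent of
$\vt$. They have the distributions $\mathrm{Beta}(k_j/2,e_j/2)$, and these dominate $\mathrm{Beta}(1/2,1/2)$
stochastically. Let
$$
\pi=\frac{|\xi'|^2\,|\xi''|^2}{\sin^2\vt\,\cos^2\vt}\in[0,1].
$$

We always start $\widetilde X$ from the conditional invariant law given $X_0$. By symmetry, conditioning on $\vt$
commutes with the lifted semigroup. Hence $\widetilde X_s$ has the conditional invariant law given the past of $X$,
see \cite{RP}. The same holds given the whole path of $X$, since $X$ is Markov in the filtration of $\widetilde X$.
In dimension $d$ we thus get processes $\pi_1,\ldots,\pi_d$ and a constant $c_1$ such that
\begin{equation}\label{share}
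\PP\big(\pi_i(s)\le2c_1\,\big|\,X\big)\le1/8,\qquad s>0.
\end{equation}

\subsection*{Solutions and states}
Until Section \ref{sec:cons},  $f$ is a nonconstant, strictly positive polynomial and $u_t=P_tf$. Fix a smooth, concave, nondecreasing
function $\Phi$ with $\Phi(r)=r$ in $[0,1]$ which is constant in $[2,\infty)$. Then $w_t=\Phi(u_t)$ satisfies
$$
\partial_tw=\cL w+\nu,\qquad\nu=-\tfrac12\Phi''(u)|\nabla u|^2\ge0.
$$
We integrate this equation, and also the one for $\Psi(u)$, where $\Psi''=(\Phi')^2$ and $\Psi(0)=\Psi'(0)=0$. The result is
\begin{equation}\label{energy}
\int_0^\inf\!\!\int\big(\nu+|\nabla w|^2\big)\,d\mu\,dt\lesssim\|f\|_1,
\end{equation}
the $t$ integral being over the whole half-line.

A dyadic interval $I=[t_0,t_0+|I|)$ is \emph{admissible} if $|I|\le1$ and $t_0\ge|I|$. The maximal admissible intervals,
called \emph{roots}, are $[2^{-k},2^{1-k})$ and $[k,k+1)$ with $k\ge1$. We write $I^+=I+|I|$ and
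$I^*=[t_0,t_0+3|I|)$. Further, $w_I$ is the average of $w_t$ over $t\in I$, and $h_I=w_{I^+}-w_I$.

A \emph{state} is a triple $z=(I,\rho,x)$, where $I$ is admissible, $|I|/2<\rho\le|I|$ and $x\in[0,\pi/2]^d$.
Here $\rho$ is the time that remains for the diffusion, which is now at $x$. The \emph{background} of $z$ is
$$
b(z)=P_\rho w_{I^+}(x).
$$
Fix a small dyadic number $r_0$, and call the admissible intervals of length $r_0$ \emph{leaves}. For $|I|\ge r_0$, put
$$
p_\lambda(z)=P_\rho\Big[\max_{J\subset I,\ J\text{ a leaf}}\frac{|\{t\in J:u_t\ge\lambda\}|}{|J|}\Big](x).
$$
No constant below will depend on $r_0$.

\section{Preparatory results}\label{sec:prep}

\subsection*{Semiconvexity}

\begin{lem}\label{lem:semi}
Let $d=1$, and let $G_t(\vt,\varphi)$ be the kernel of $P_t$. Then $\partial_\vt^2\log G_t\ge-1/t$. Moreover, let $H$ be an
antisymmetric $k\times k$ matrix, and let $\vt(a)$ be the angle of the lifted point $(e^{aH}\xi,y_1,y_2)$. Then
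$$
\frac{d^2}{da^2}\log G_t(\vt(a),\varphi)\ge-\frac{C\|H\|^2}{t}.
$$
\end{lem}

\begin{proof}
Let $v=\log G_{t+\epsilon}(\cdot,\varphi)$ with $\epsilon>0$. This function is smooth, and even about $0$ and $\pi/2$. With
$m_1=2\alpha+1\ge0$ and $m_2=2\beta+1\ge0$, the function $A=v''$ satisfies
$$
\partial_tA=\cL A+v'A'+A^2+m_1\frac{v'\cot\vt-A}{\sin^2\vt}+m_2\frac{-v'\tan\vt-A}{\cos^2\vt}.
$$
Suppose that $A(t,\cdot)$ has a negative minimum $A_0$. Then $A_0\vt\le v'\le-A_0(\pi/2-\vt)$, so that $v'\cot\vt$ and
$-v'\tan\vt$ are at least $A_0$. At an interior minimum point we get $\partial_tA\ge A^2$. If the minimum is at $0$, write
$A=A_0+A_1\vt^2+\cdots$ with $A_1\ge0$. The right-hand side at $0$ is then
$$
(1+m_1)A_1+A_0^2-m_1(2A_1+A_0)/3-m_2A_0\ge A_0^2.
$$
The other endpoint is similar. The minimum principle gives $A\ge-1/t$, and we let $\epsilon\to0$.

For the second claim, assume by symmetry that $\vt\le\pi/4$, and by continuity that $\vt>0$. Let dots denote derivatives in
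$a$. From $\sin^2\vt=|\xi'|^2+y_1$ we obtain
$$
\dot\vt=\frac{\langle\xi',\dot\xi'\rangle}{\sin\vt\cos\vt},\qquad
\ddot\vt=\frac{|\dot\xi'|^2+\langle\xi',\ddot\xi'\rangle-\dot\vt^2\cos2\vt}{\sin\vt\cos\vt}.
$$
Since $|\xi'|\le\sin\vt$, we have $\dot\vt^2\cos^2\vt\le|\dot\xi'|^2\le\|H\|^2$, and therefore
$-C\|H\|^2\le\ddot\vt\le C\|H\|^2/\vt$. For $v=\log G_t$, we know that $v''\ge-1/t$ and $-\vt/t\le v'\le\pi/(2t)$.
Thus $v''\dot\vt^2+v'\ddot\vt\ge-C\|H\|^2/t$.
\end{proof}

\subsection*{Rotated paths}
In the next result, the filtration of $\widetilde X$ may be enlarged by variables independent of $\widetilde X$.

\begin{prop}\label{prop:rot}
Let $v$ be a predictable $\R^d$-valued process, which vanishes outside a time interval of length at most $r\le1$, and assume that
$\int|v|^2ds\le\cE$. For each $a\in\R$, there are a process $X^a$ and a continuous positive martingale $D^a$ with the following
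properties.
\begin{itemize}
\item[(i)] $X^a=X$ and $D^a=1$ if $a=0$, and also as long as $v$ has been zero. Under $\PP^a=D^a\PP$, the process $X^a$ is
the $\cL$-diffusion. If $v$ vanishes after some stopping time, then $X^a$ evolves from that time on as the $\cL$-diffusion under $\PP$.
\item[(ii)] $d\langle\log D^a\rangle\le a^2|v|^2ds$, and
$\big|\frac d{ds}\langle\log D^a,B_i\rangle+a\pi_iv_i\big|\le a^2\sqrt\cE\,|v_i|$.
\item[(iii)] For all $s$ and $t$, the function $a\mapsto\log u_t(X^a_s)+Ca^2r\cE/t$ is convex.
\end{itemize}
\end{prop}

\begin{proof}
In the $i$th coordinate, let
$$
E_i=\frac{\xi'\otimes\xi''-\xi''\otimes\xi'}{\sin\vt\cos\vt},\qquad H_i(s)=\int_0^sv_iE_i\,ds'.
$$
Then $\|E_i\|\le1$ and $\sum_i\|H_i\|^2\le r\cE$, and the derivative of $\vt$ in the direction $E_i\xi$ is $\pi_i$.
Replace $\xi$ by $e^{aH_i}\xi$, keep $y_1$ and $y_2$, and let $X_i^a$ be the resulting angle. We have
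$$
d\big(e^{aH_i}\xi\big)=e^{aH_i}\big(d\xi+V_i\,ds\big),\qquad
V_i=v_i\int_0^ae^{-a'H_i}E_i\,e^{a'H_i}\xi\,da'.
$$
Here $V_i\perp\xi$, $|V_i|\le|av_i|$ and $|V_i-av_iE_i\xi|\le a^2\|H_i\||v_i|$. Let $D^a$ be the stochastic exponential of
$-\sum_i\int\langle V_i,dB_i^\perp\rangle$. Girsanov's theorem and rotation invariance give (i). The covariation of $B_i^\perp$
and $B_i$ is the tangential gradient of $\vt$, which has length at most $1$, and (ii) follows. Finally, $u_t$ is a positive mixture of products of
one-dimensional kernels, and mixtures of log-convex functions are log-convex. So Lemma \ref{lem:semi} implies (iii).
\end{proof}

\subsection*{The local energy}
For an admissible interval $J$, define the function
\begin{align*}
q_J(r,\cdot)=\;&\int_{J^*}\Big(\Gamma(P_rw_t)+|\cL P_rw_t|^2+r|\nabla\cL P_rw_t|^2\Big)\,dt\\
&+|\nabla P_rh_J|^2+|\nabla P_rh_{J^+}|^2 .
\end{align*}
For a state $z=(I,\rho,x)$, let
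$$
\cS_0[u](z)=\int_IP_\rho|\nabla w_t|^2(x)\,dt+\sum_{J\subset I}\int_{|J|/2}^{\min(|J|,\rho)}P_{\rho-r}\big[q_J(r,\cdot)\big](x)\,dr,
$$
where the sum is over all dyadic subintervals, including $I$. The \emph{local energy} is
$$
\cS(z)=\cS[u](z)=\sum_{k\ge0}2^{k/2}\,\cS_0[2^{-k}u](z).
$$
It is finite and positive, and
\begin{equation}\label{scale}
\cS[2^{-j}u]\le2^{-j/2}\,\cS[u],\qquad j\ge0.
\end{equation}

Let $\chi_I$ be the function which equals $1$ to the left of $I^+$, decreases linearly to $0$ in $I^+$, and vanishes
to the right of $I^+$. For $t\in I$, the equation for $w$ gives two expressions for the same quantity,
\begin{equation}\label{bt}
b_t(z):=P_\rho w_t(x)+\int_t^\infty\chi_I(t')P_\rho\nu_{t'}(x)\,dt'
=b(z)-\int_t^\infty\chi_I(t')\,\cL P_\rho w_{t'}(x)\,dt'.
\end{equation}
By the first expression, $b_t\ge P_\rho w_t$, and $b_t$ can only decrease when $I$ is replaced by its half containing $t$.

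\begin{lem}\label{lem:energy}
Let $z=(I,\rho,x)$ be a state.
\begin{itemize}
\item[(a)] $|I|\int_{I\cup I^+}|\cL P_\rho w_t(x)|^2dt+|I|\,|\nabla P_\rho w_{I^+}(x)|^2\lesssim\cS(z)$.
In particular, $|b_t(z)-b(z)|\lesssim\cS(z)^{1/2}$ for $t\in I$.
\item[(b)] If $0<\delta\le\lambda\le1$, $|I|\ge r_0$ and $b(z)\le\lambda-\delta$, then
$p_\lambda(z)\lesssim\delta^{-2}\,r_0^{-1}|I|\,\cS(z)$.
\item[(c)] $\sum_{I\text{ root}}\int\cS(I,|I|,x)\,d\mu(x)\lesssim\|f\|_1$.
\end{itemize}
\end{lem}

\begin{proof}
Let $J_1,J_2$ be the halves of $I$. For $|I|/4<r\le|I|/2$, we have
$|\cL P_\rho w_t|^2\le P_{\rho-r}|\cL P_rw_t|^2$, and \eqref{grad} gives the same for $|\nabla P_\rho h_J|^2$.
Now $I\cup I^+\subset J_1^*\cup J_2^*$ and $2h_I=h_{J_1}+2h_{J_2}+h_{J_2^+}$. Averaging in $r$, we bound the first term in (a), and also
$|I||\nabla P_\rho h_I|^2$, by the contributions of $J_1$ and $J_2$ to $\cS$. Since
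$|I||\nabla P_\rho w_I|^2\le\int_IP_\rho|\nabla w_t|^2dt$, (a) follows.

In (b) we may assume that $\cS(z)\le c\delta^2$. Then $P_\rho w_t(x)\le\lambda-\delta/2$ for $t\in I$. Chebyshev's inequality and
\eqref{grad} give $P_\rho\mathbf 1_{\{u_t\ge\lambda\}}(x)\lesssim\delta^{-2}\rho P_\rho|\nabla w_t|^2(x)$. Integrate in $t$, and
estimate the maximum over the leaves by the sum.

For (c), observe that \eqref{bochner} and the spectral theorem imply
$$
\int_0^\infty\!\!\int\Big(\Gamma(P_rw_t)+|\cL P_rw_t|^2+r|\nabla\cL P_rw_t|^2\Big)\,d\mu\,dr\lesssim\|\nabla w_t\|_2^2.
$$
Each pair $(t,r)$ occurs for at most three intervals $J$. Next, the functions $|J|^{-1/2}(\mathbf 1_{J^+}-\mathbf 1_J)$ satisfy Bessel's
inequality, by Schur's test. Indeed, each of them is orthogonal to all but a bounded number of those $k$ generations away, and
these inner products are $O(2^{-k/2})$. Thus $\sum_J|J|\|\nabla h_J\|_2^2\lesssim\int\|\nabla w_t\|_2^2\,dt$. By \eqref{energy}, the
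sum in (c) with $\cS_0[2^{-k}u]$ in place of $\cS$ is $\lesssim2^{-k}\|f\|_1$. It remains to sum in $k$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The main work is the following local estimate. Put $n_0=10^5$.

\begin{prop}\label{prop:local}
If $0<\delta\le\lambda\le1$ and $z=(I,\rho,x)$ is a state with $|I|\ge r_0$ and $b(z)\le\lambda-\delta$, then
\begin{equation}\label{local}
p_\lambda(z)\le K\delta^{-n_0}\,\cS(z),
\end{equation}
with an absolute constant $K$.
\end{prop}

For fixed $d$, $\alpha$, $\beta$ and $r_0$, let $K$ be the best constant in \eqref{local}, taken over all $f$, $\lambda$, $\delta$ and $z$.
By Lemma \ref{lem:energy}(b) it is finite, so it suffices to prove that $K\le K/2+C$. We fix $f$, $\lambda$, $\delta$ and an initial state
$z_0=(I_0,\rho_0,x_0)$ as in the proposition, and write
$$
K'=K\delta^{-n_0},\qquad\kappa=1/100,\qquad m_0=\lceil n_0\log(1/\delta)+C_*\rceil,\qquad\varepsilon=e^{-m_0}.
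$$
The large absolute constant $C_*$ is chosen last, and no other constant depends on it until Step 5. The proof of the theorem runs as follows.
\begin{itemize}
\item[\textbf{1.}] Construct a random path of states, tilted by the local energy.
\item[\textbf{2.}] Stop this path, and count its visits to each energy level.
\item[\textbf{3.}] Show that the background hardly rises while the energy is small, also along rotated paths.
\item[\textbf{4.}] Use rotations and \eqref{local} to bound the number of visits.
\item[\textbf{5.}] Deduce Proposition \ref{prop:local}.
\item[\textbf{6.}] Sum over the roots.
\end{itemize}

\subsection*{Step 1}
Under $\PP$, run the lifted diffusion from $x_0$ for $0\le s\le\rho_0$, and put $\rho=\rho_0-s$. Independently, choose $\tau$
uniformly in $I_0$. Let $I=I_s$ be the dyadic interval containing $\tau$ with $|I|/2<\rho\le|I|$, and $z_s=(I,\rho,X_s)$.
The period during which a given interval is current is its \emph{phase}, and the phases are separated by \emph{cuts}.

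We also reveal a little information about the later digits of $\tau$. At the start of the phase of $I$, a sign $\epsilon_{I,J}$ is drawn for each
proper dyadic subinterval $J$ of $I$. Put
$$
\eta_I(t)=c_0\sum_{k\ge1}2^{-k/4}\sum_{J\subset I,\ |J|=2^{-k}|I|}\epsilon_{I,J}\mathbf 1_J(t),
$$
with $c_0$ so small that $|\eta_I|\le1/2$. Given $\tau$, these signs have density $1+\eta_I(\tau)$ with respect to fair independent signs.
They are independent of the diffusion and of the signs of other phases.

Let $\cF_s$ be generated by $\widetilde X$, the intervals and the signs up to time $s$. Given $\cF_s$, the density of $\tau$ in $I$ is proportional to
$\psi=\prod_{I\subset I'\subset I_0}(1+\eta_{I'})$. The factor $k$ generations above $I$ oscillates by $O(2^{-k/4})$ in $I$. Hence
$\sup_I\psi\simeq\inf_I\psi$.

For $t\in I_0$, let $I(t,s)$ be the interval that is current at time $s$ when $\tau=t$, and consider
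$$
|\nabla w_t|^2(X_{\rho_0})+\int_0^{\rho_0}\frac{q_{I(t,s)}(\rho,X_s)}{|I(t,s)|}\,ds.
$$
Form this quantity for each solution $2^{-k}u$, and sum with the weights $2^{k/2}$. Call the result $g_t^\infty$, and let $g_t=g_t(s)$ be its
conditional expectation given the path $X$ up to time $s$. We write $dg_t=\langle\zeta_t,dB\rangle$, and define
$$
S=\int_Ig_t\,dt,\qquad M=\EE[g_\tau^\infty\,|\,\cF_s]=\frac{\int_I\psi g_t\,dt}{\int_I\psi\,dt}.
$$
Then $|I|M\simeq S\ge\cS(z_s)$, and $S_0=\cS(z_0)$. The \emph{level} $S$ is a continuous martingale in each phase, and decreases at cuts.

The tilted measure is $\QQ=(g_\tau^\infty/M_0)\,\PP$. Under $\QQ$, the process $B$ has the $\cF_s$-drift
$$
U=\frac{\int_I\psi\zeta_t\,dt}{\int_I\psi g_t\,dt}.
$$
We use two clocks, both starting at $0$:
$$
dT=|U|^2ds,\qquad
d\cT=\Big(\int_I\psi g_t\,dt\Big)^{-2}\sum_{k\ge0}2^{-3k/4}\sum_{J\subset I,\ |J|=2^{-k}|I|}\Big|\int_J\psi\zeta_t\,dt\Big|^2ds.
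$$
Notice that $dT\le d\cT$. Within a phase and in the clock $T$, the process $\log M$ is under $\QQ$ a Brownian motion with drift $1/2$.

Given rotated paths as in Proposition \ref{prop:rot}, a superscript $a$ indicates a quantity computed from $X^a$, with the same $\tau$ and
the same signs. Under $\PP^a$, the triple $(X^a,\tau,\text{signs})$ has the original law. Therefore
$$
R^a=M^aD^a/M
$$
is a $\QQ$-martingale, equal to $1$ until the rotation starts. Further, let $s$ be a stopping time and $\mathcal A\in\cF_s$. If $E$ is a set of
triples such that $(X^a,\tau,\text{signs})\in E$ on $\mathcal A$, then
\begin{equation}\label{charge}
\EE_\QQ[R_s^a;\mathcal A]\le\QQ(E).
\end{equation}

\subsection*{Step 2}
Let $\sigma_0$ be the first time at which one of the following holds:
\begin{equation}\label{stop}
S\ge\varepsilon,\qquad p_\lambda(z_s)\le K'S/4,\qquad|I|=r_0,\qquad b(z_s)\ge\lambda-3\delta/4.
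\end{equation}
This time does not depend on the signs. For an integer $m$, let $\cN_m(s)$ be the number of integers $n\ge0$ such that $S\ge e^{-m}$ at
some time up to $s$ at which $T\in[n,n+1)$. Let $\sigma$ be the minimum of $\sigma_0$ and the first time at which
$\cN_m\ge e^{\kappa m/2}$ for some $m\ge m_0$. Put
$$
W_m=\EE_\QQ\,\cN_m(\sigma).
$$
Before $\sigma_0$ there are finitely many phases, and $M$ stays between two positive numbers. So $\sup_mW_m\le1+\EE_\QQ T(\sigma)<\infty$.

The purpose of the signs is to make $T$ control $\cT$.

\begin{lem}\label{lem:clock}
For $k\ge0$,
$$
\EE_\QQ\int_0^\sigma\min(1,e^kS)^\kappa\,d\cT\lesssim\sum_{j\ge m_0}e^{-\kappa(j-k)_+}(W_{j+1}+1).
$$
\end{lem}

\begin{proof}
Let $\sigma^*$ be the minimum of $\sigma_0$ and the end of the phase containing $\sigma$. At a fixed time $s$, condition on $\cF_s$
with the signs of the current phase left out. This determines $S$ and the event $\{s<\sigma^*\}$. The conditional $\QQ$-density of the
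current signs lies between $1/2$ and $3/2$. Write $\psi=\psi^-(1+\eta_I)$, and
$$
A_k=\Big(\int_I\psi^-g_t\,dt\Big)^{-2}\sum_{J\subset I,\ |J|=2^{-k}|I|}\Big|\int_J\psi^-\zeta_t\,dt\Big|^2.
$$
By orthogonality of fair signs, the conditional mean of $dT/ds$ is $\simeq\sum_k2^{-k/2}A_k$. That of $d\cT/ds$ is
$$
\lesssim\sum_k2^{-3k/4}\Big(A_k+\sum_{k'>k}2^{-k'/2}A_{k'}\Big)\lesssim\sum_k2^{-k/2}A_k.
$$
We may thus replace $\int_0^\sigma\ldots d\cT$ by $\int_0^{\sigma^*}\ldots dT$. The $T$-time spent with $e^{-j-1}<S\le e^{-j}$ before $\sigma$ is
at most $\cN_{j+1}(\sigma)$. Between $\sigma$ and $\sigma^*$ its expectation is bounded, because $\log M$ is then a Brownian motion with drift.
\end{proof}

\subsection*{Step 3}
The next lemma will be applied both to $X$ itself and to rotated paths.

\begin{lem}\label{lem:back}
Let $s_0\le s'\le\sigma$ be stopping times. Assume that $v=0$ before $s_0$, that $|av|\le|U|$, and that $S/D^a\le y$ in $[s_0,s']$, for some
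number $y>0$. Then, with probabilities and expectations conditioned on $\cF_{s_0}$,
$$
\QQ\Big(\sup_{[s_0,s']}b^a\ge b(z_{s_0})+\frac\delta4\Big)\lesssim
\frac{\sqrt y}{\delta^2}\bigg(1+\EE_\QQ\int_{s_0}^{s'}\Big(\frac S{yD^a}\Big)^\kappa d\cT\bigg).
$$
\end{lem}

\begin{proof}
We may assume that $y\le c\delta^4$. Put $\varphi=|I|M/D^a\lesssim y$, and let $c_2$ be small. If $\cS(z^a_s)\ge c_2\delta^2$ at some time
in $[s_0,s']$, then $R^a\gtrsim\delta^2/y$ at that time. This has probability $\lesssim y/\delta^2$. So we may stop $s'$ when $\cS(z^a_s)$ reaches
$c_2\delta^2$, and also when $b^a$ first becomes at least $b(z_{s_0})+\delta/4$. In the rest of the proof, all functions of the space variable are evaluated at $X^a_s$.
Let
$$
Z=|\nabla P_\rho w_{I^+}|^2,\qquad\Omega^2=Z+q_I(\rho,\cdot).
$$

We first claim that
\begin{equation}\label{omega}
\EE_\QQ\int_{s_0}^{s'}\varphi^{-\kappa}\Omega^2\,ds\lesssim y^{1-\kappa}.
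\end{equation}
Put $\gamma=1-\kappa$ and $N=M/D^a$. This is a $\PP^a$-martingale, and the density of $\QQ$ with respect to $\PP^a$ is proportional to it. So the left-hand side
of \eqref{omega} is $N_{s_0}^{-1}\EE^a\int\varphi^\gamma\Omega^2|I|^{-1}ds$. Given $\cF_{s_0}$, the variable $\tau$ is uniform in $I_{s_0}$ up to
constant factors. The definition of $\cS$ then gives
\begin{equation}\label{dep}
\EE^a\int_{s_0}^{\rho_0}\frac{q_I}{|I|}\,ds\lesssim\frac{\cS(z_{s_0})}{|I_{s_0}|}\lesssim N_{s_0},
\end{equation}
which takes care of $q_I$. For $Z$, we apply It\^o's formula under $\PP^a$ to
$$
\Xi=\rho^{1/2}|I|^{-1/2}Z\varphi^\gamma=\rho^{1/2}|I|^{\gamma-1/2}ZN^\gamma.
$$
Within a phase, let $\omega\,ds=d\langle\log N\rangle$ and $\Gamma=\Gamma(P_\rho w_{I^+})$; note that $\Gamma\le q_I/|I|$. By \eqref{bochner}, the drift of $ZN^\gamma$ is at most
$$
N^\gamma\big(\Gamma+2\gamma\sqrt{Z\Gamma\omega}-\tfrac12\gamma\kappa Z\omega\big)\lesssim N^\gamma\Gamma.
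$$
Hence the drift of $\Xi$ is at most $(-cZ+Cq_I)\varphi^\gamma/|I|$.

At a cut, $I$ is replaced by one of its halves $J_1,J_2$, and $w_{I^+}$ changes by a fixed
linear combination of $h_{J_1}$, $h_{J_2}$ and $h_{J_2^+}$. So $Z$ becomes at most $\frac43Z+C\sum|\nabla P_\rho h|^2$, with the sum over these three
functions. By \eqref{grad}, this sum is controlled by the conditional expectation of $\int q_I|I|^{-1}ds$ over the next phase. Moreover, $N^\gamma$ is a
supermartingale, and $\frac43\,2^{1/2-\gamma}<1$. By \eqref{dep}, the cuts therefore increase the expectation of $\Xi$ by at most $Cy^\gamma N_{s_0}$ in total.
Finally, $\Xi_{s_0}\lesssim y^\gamma N_{s_0}$ by Lemma \ref{lem:energy}(a). Since $\Xi\ge0$, we obtain \eqref{omega}.

Now take a nondecreasing function $\Theta$ which is $0$ up to $b(z_{s_0})+\delta/20$ and $1$ from $b(z_{s_0})+\delta/5$ on, with
$|\Theta'|\lesssim\delta^{-1}$ and $|\Theta''|\lesssim\delta^{-2}$. Recall $b_t$ from \eqref{bt}. If $c_2$ is small enough, Lemma \ref{lem:energy}(a) shows that
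$\Theta(b_\tau)$ is $0$ at time $s_0$, and that it is $1$ at time $s'$ on the event to be estimated. At cuts it can only decrease. Between cuts, and given $\tau$, the process $b_\tau$ is a
$\PP^a$-martingale. When $\tau$ is included in the filtration, the density of $\QQ$ with respect to $\PP^a$ is proportional to $g_\tau/D^a$.

Put $Y_t=\nabla\Theta(b_t)$. The second expression in \eqref{bt} gives $\sup_{t\in I}|\nabla b_t|\lesssim\Omega$ and $\partial_tb_t=\cL P_\rho w_t$. Since
$|I|\int_I|\cL P_\rho w_t|^2dt\lesssim\delta^2$, it follows that
\begin{equation}\label{Y}
\sup_{t\in I}|Y_t|^2+|I|\int_I|\partial_tY_t|^2dt\lesssim\delta^{-2}\Omega^2.
\end{equation}
We compute the $\QQ$-drift of $\Theta(b_\tau)$ and average it over $\tau$ given $\cF_s$. The result is at most
\begin{equation}\label{drift}
\frac{\int_I\langle Y_t,\mathsf M\zeta_t\rangle\psi\,dt}{\int_I\psi g_t\,dt}+C\delta^{-1}\Omega|U|+C\delta^{-2}\Omega^2.
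\end{equation}
Here $\mathsf M$ is the covariation matrix of the Brownian motions driving $X^a$ and $X$, a contraction which does not depend on $t$. The second term comes from $D^a$.

Expand $Y_t$ in dyadic martingale differences in $I$. The difference of order $k\ge1$ is constant on each $J$ with $|J|=2^{-k}|I|$, and the sum of
the squares of these constants is $\lesssim2^{-k}|I|\int_I|\partial_tY_t|^2dt$. By \eqref{Y} and the Cauchy--Schwarz inequality, the first term of
\eqref{drift} is thus $\lesssim\delta^{-1}\Omega\,(d\cT/ds)^{1/2}$. So is the second. Finally,
$$
\Omega\Big(\frac{d\cT}{ds}\Big)^{1/2}+\Omega^2\lesssim y^{\kappa-1/2}\varphi^{-\kappa}\Omega^2+\sqrt y\,\Big(\frac\varphi y\Big)^\kappa\frac{d\cT}{ds}.
$$
Integrating and using \eqref{omega}, we get the lemma.
\end{proof}

\subsection*{Step 4}
This is the only step in which semiconvexity is used.

\begin{lem}\label{lem:count}
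If $C_*$ is large enough, then $W_m\lesssim(m/\delta)^{54}$ for all $m\ge m_0$.
\end{lem}

\begin{proof}
Let $\cW=1+\sup_{m\ge m_0}(\delta/m)^{54}W_m$, which is finite. Fix $m\ge m_0$, and set
$$
\ell=m/\delta,\qquad A=\ell^2,\qquad L=\lceil\ell^{14}\rceil,\qquad y=\ell^{-2000}.
$$
For large $C_*$, the number $\ell$ is large and $y\ge e^{-m}$. We call a quantity \emph{negligible} if it is $\lesssim\cW\ell^{53}$. It is enough to prove that
$W_m\le C\ell^{54}$ up to negligible terms, since this gives $\cW\le C+C\cW/m_0$.

\smallskip\noindent\emph{Windows.}
For an integer $n\ge0$, let $s_j$ be the first time at which $T=n+jL$, for $j=0,1,2,3$. We call $[s_0,s_3]$ the $n$th window.
Let $\mathcal A_n$ be the event that $s_3<\sigma$ and that $S\ge e^{-m}$ at some time with $T\in[n+L,n+L+1)$. Then
$W_m\le CL+\sum_n\QQ(\mathcal A_n)$.

We first discard the windows that start at a very low level. Let $\Lambda$ be the stochastic exponential of $\int\langle U,dB\rangle$, started at $s_0$ and stopped when
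$T=n+L+1$ or at $\sigma$. Under $\Lambda^{-1}\QQ$, the process $B$ has no drift, so that $S$ is a supermartingale and $\Lambda^2$ has mean at most $e^{L+1}$. If $S_{s_0}<e^{-j}$ with
$j\ge5L$, the Cauchy--Schwarz inequality gives
$$
\QQ(\mathcal A_n\,|\,\cF_{s_0})\le e^{(L+1)/2}e^{(m-j)/2}\le e^{-j/4}.
$$
These windows contribute at most $\sum_{j\ge5L}e^{-j/4}W_{j+1}$, which is negligible. The expected number of other windows starting before $\sigma$ is at most
$W_{5L}\lesssim\cW\ell^{810}$. So in these we may disregard $O(m)$ events per window, each of conditional probability $O(\ell^{-900})$. Such events will be called \emph{rare}.

Let $j_*=\lceil\log(L^3/y)\rceil$. Let $E_n$ be the event that $\cN_{j_*}(s_0)<e^{\kappa j_*/2}$ and that $S\ge e^{-j_*}$ at some time with $T\in[n,n+20L]$.
The first condition always holds if $s_0<\sigma$; when $j_*<m_0$, this is because $S<\varepsilon$ before $\sigma$. Any path belongs to $O(Le^{\kappa j_*/2})$ of the events $E_n$. Hence
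\begin{equation}\label{En}
\sum_n\QQ(E_n)\lesssim L\,(L^3/y)^{\kappa/2}\lesssim\ell^{25}.
\end{equation}
We shall map $\mathcal A_n$ into $E_n$ by a rotation.

\smallskip\noindent\emph{The rotation.}
Define a process $r$, starting from $0$ at $s_0$, by
$$
dr=\epsilon\sum_i\pi_iU_i^2\,ds.
$$
Here $\epsilon=1/(c_1L)$ in $[s_0,s_1]$ until $r$ reaches $1$, and $\epsilon=-1/(c_1L)$ in $[s_2,s_3]$ until $r$ reaches $0$. At all other times, and after $\sigma$, we let $\epsilon=0$.

Let $\mathcal G$ be the event that $r(s_1)=1$ and $r(s_3)=0$. Condition on $X$, $\tau$ and all the signs, and suppose that $s_3<\sigma$. The bound \eqref{share} remains valid under $\QQ$,
whose density is a function of these variables. So in each of the intervals $[s_0,s_1]$ and $[s_2,s_3]$, the part of $\int\sum_iU_i^2ds=L$ coming from terms with $\pi_i\le2c_1$ is less
than $L/2$ with probability at least $3/4$. It follows that $\QQ(\mathcal A_n)\le2\QQ(\mathcal A_n\cap\mathcal G)$, and the same holds with any restriction on $S_{s_0}$.

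Consider $\sup Se^{kr}$ over the window, for $k=0,1,\ldots,m$. It grows by a factor at most $e$ when $k$ increases by $1$. On $\mathcal A_n\cap\mathcal G$, it is at least $1$ for $k=m$. If it exceeds $y$ already for
$k=0$, then $E_n$ occurs. Otherwise, one of the events
$$
\mathcal A_{n,k}=\Big\{s_3<\sigma,\ \ r(s_3)=0,\ \ y/e\le\sup_{[s_0,s_3]}Se^{kr}\le y\Big\},\qquad0\le k\le m,
$$
occurs. Fix $k$, and apply Proposition \ref{prop:rot} with $v=k\epsilon U$, so that $\cE\simeq m^2/L$. We use the two values $a=1$ and $a=-A$, for which $|av|\le|U|$.

By part (ii) of the proposition, under $\QQ$
$$
\log D^a=-akr+O\big(A^2m\sqrt\cE+A^2\cE\big)+\text{a martingale}.
$$
The error term is $O(1/\ell)$, and the martingale has quadratic variation at most $A^2\cE\lesssim\ell^{-8}$. So outside a rare event,
$|\log D^a+akr|<1$ throughout the window for both values of $a$. Let $s'$ be the first among $s_3$, $\sigma$, the first time in the window at which $Se^{kr}>y$, and the first time at which one of these two bounds fails.
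Outside that rare event, $s'=s_3$ on $\mathcal A_{n,k}$. We may assume that $S_{s_0}\le y$, and then $S/D^a\le ey$ in $[s_0,s']$.

We apply Lemma \ref{lem:back} with $ey$ in place of $y$, and note that $\delta^{-2}\sqrt y\le\ell^{-998}$. The term $1$ in the lemma gives a rare event. In the other term, the integrand is
$\lesssim\min(1,e^{2m}S)^\kappa$, and each time belongs to $O(L)$ windows. By Lemma \ref{lem:clock}, its sum over $n$ and $k$ is $\lesssim m\ell^{-998}Lm\cW\ell^{54}$, which is negligible.
Since $b(z_{s_0})<\lambda-3\delta/4$, we may thus assume that
\begin{equation}\label{low}
b(z^a_{s_3})\le\lambda-\delta/2,\qquad a=1,\,-A.
\end{equation}

\smallskip\noindent\emph{Convexity.}
Let $t\in I_{s_3}$. The time remaining at $s_0$ is at most $|I_{s_0}|\le t$. By Proposition \ref{prop:rot}(iii), the function $\Lambda_t(a)=\log u_t(X^a_{\rho_0})$ therefore satisfies
$$
\Lambda_t(0)\le\frac{A\Lambda_t(1)+\Lambda_t(-A)}{A+1}+CA\cE,\qquad\text{where }CA\cE\le\delta/8.
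$$
If $\Lambda_t(0)\ge\log\lambda$ and $\Lambda_t(1)<\log\lambda-\delta/4$, it follows that $\Lambda_t(-A)\ge\log\lambda+(A-1)\delta/8$. With $j=\lfloor\ell\rfloor$, we get the implication
$$
u_t(X_{\rho_0})\ge\lambda\quad\Longrightarrow\quad u_t(X^1_{\rho_0})\ge\lambda-\delta/4\quad\text{or}\quad2^{-j}u_t(X^{-A}_{\rho_0})\ge\lambda.
$$
After $s_3$, all three processes are $\cL$-diffusions under $\PP$. Hence
$$
p_\lambda[u](z_{s_3})\le p_{\lambda-\delta/4}[u](z^1_{s_3})+p_\lambda[2^{-j}u](z^{-A}_{s_3}).
$$
The left-hand side exceeds $K'S/4$, since $s_3<\sigma_0$. The background of $2^{-j}u$ is at most that of $u$. So by \eqref{low}, the estimate \eqref{local} applies to both terms
on the right, with $\delta/4$ in place of $\delta$. Using \eqref{scale} and cancelling $K'$, we get $S\lesssim S^1+2^{-j/2}S^{-A}$ at time $s_3$. But $r(s_3)=0$, so that $D^a\simeq1$ at this time, and
$$
R^1_{s_3}+2^{-j/2}R^{-A}_{s_3}\gtrsim1.
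$$
The event $R^{-A}_{s_3}\ge2^{j/4}$ is rare. We conclude that $R^1_{s_3}\ge c_3$ on $\mathcal A_{n,k}$, apart from events whose total contribution is negligible.

\smallskip\noindent\emph{Counting.}
Let $s_*$ be the first time in the window at which $Se^{kr}\ge y/e$. If $s_*\le s'$, then $S_{s_*}\ge e^{-2m-1}$. By the martingale property,
$$
\QQ\big(s_*\le s',\ R^1_{s_*}<L^{-2},\ R^1_{s_3}\ge c_3\big)\lesssim L^{-2}\,\QQ(s_*\le s').
$$
The sum of this over $n$ and $k$ is $\lesssim mL^{-1}W_{2m+1}$, which is negligible. We may thus assume that $R^1_{s_*}\ge L^{-2}$.

Let $V$ be the continuous part of the quadratic variation of $\log R^1$. Then $(R^1)^{1/2}e^{V/8}$ is a $\QQ$-supermartingale. So it is rare that both $R^1_{s_*}\ge L^{-2}$ and $V_{s_*}>L$.
What remains of $\mathcal A_{n,k}$ is contained in the $\cF_{s_*}$-measurable event
$$
\mathcal B_{n,k}=\big\{s_0<\sigma,\ \ s_*\le s',\ \ R^1_{s_*}\ge L^{-2},\ \ V_{s_*}\le L\big\}.
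$$
On this event, we have at time $s_*$
$$
S^1\simeq R^1S/D^1\gtrsim L^{-2}Se^{kr}\gtrsim L^{-2}y,
$$
so that $S^1\ge e^{-j_*}$. Moreover, $\log M^1=\log R^1+\log M-\log D^1$. Thus the clock $T^1$ of the rotated path advances by at most $3(L+3L+1)\le20L$ between $s_0$ and $s_*$.
Up to $s_0$, the rotated path coincides with the original one. So on $\mathcal B_{n,k}$ it belongs to $E_n$, and \eqref{charge} gives $\QQ(\mathcal B_{n,k})\le L^2\,\QQ(E_n)$.

Summing over $k$ and $n$ and using \eqref{En}, we see that $W_m\lesssim mL^2\ell^{25}\lesssim\ell^{54}$ up to negligible terms.
\end{proof}

\subsection*{Step 5}
We can now prove Proposition \ref{prop:local}. For $m\ge m_0$, we have $e^{-m/400}\le\delta^{250}e^{-C_*/400}$. So Lemma \ref{lem:count} and Markov's inequality give
$$
\QQ(\sigma<\sigma_0)\lesssim\sum_{m\ge m_0}e^{-m/200}(m/\delta)^{54}\lesssim e^{-C_*/400}.
$$
If $S_0\ge\varepsilon$, then $p_\lambda(z_0)\le\cS(z_0)/\varepsilon$, which is better than \eqref{final} below. Otherwise we apply Lemma \ref{lem:back} with $a=0$, $y=\varepsilon$, $s_0=0$ and $s'=\sigma$.
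Together with Lemmas \ref{lem:clock} and \ref{lem:count}, it yields
$$
\QQ\Big(\sup_{[0,\sigma]}b\ge\lambda-3\delta/4\Big)\lesssim\delta^{-2}e^{-m_0/2}(m_0/\delta)^{54}\lesssim e^{-C_*/4}.
$$
We now fix $C_*$ so large that the last alternative in \eqref{stop} holds at $\sigma_0$ with $\QQ$-probability at most $4^{-n_0-1}$.

The quantity $p_\lambda(z_s)$ is a $\PP$-martingale in each phase, and at a cut it is at most the sum of its values for the two halves. So $p_\lambda(z_s)/|I|$ is a submartingale in the filtration
generated by $X$ and the intervals. In this filtration, the density of $\QQ$ is proportional to $S/|I|$. Therefore
$$
\frac{p_\lambda(z_0)}{\cS(z_0)}\le\EE_\QQ\Big[\frac{p_\lambda(z_{\sigma_0})}{S_{\sigma_0}}\Big].
$$
By \eqref{bt} and Lemma \ref{lem:energy}(a), an upward jump of $b$ at a cut is $O(\sqrt\varepsilon)$. Thus $b(z_{\sigma_0})\le\lambda-\delta/2$, provided $C_*$ was taken large enough. In the four cases of
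\eqref{stop}, the quotient $p_\lambda/S$ at $\sigma_0$ is then at most
$$
1/\varepsilon,\qquad K'/4,\qquad C\delta^{-2},\qquad4^{n_0}K',
$$
respectively. The third bound is Lemma \ref{lem:energy}(b), and the fourth is \eqref{local}. Altogether,
\begin{equation}\label{final}
p_\lambda(z_0)\le\big(K/2+e^{C_*+1}+C\big)\,\delta^{-n_0}\,\cS(z_0).
\end{equation}
Taking the supremum, we obtain $K\le K/2+C$. Proposition \ref{prop:local} is proved.

\subsection*{Step 6}
We shall show that $\mu\{\sup_tu_t>1\}\lesssim\|f\|_1$, and may assume that $\|f\|_1\le1/4$. Run the stationary diffusion for $0\le s\le1$, and write $X_{[\rho]}=X_{1-\rho}$. To each root $I$ we attach the
random state $z_I=(I,|I|,X_{[|I|]})$. We claim that
\begin{equation}\label{roots}
\PP\big(b(z_I)>1/2\text{ for some root }I\big)\lesssim\|f\|_1.
\end{equation}

If $I=[\rho,2\rho)$ with $\rho=2^{-k}$, the equation for $w$ gives
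$$
b(z_I)\le P_\rho\Big(w_0+\int_0^\infty\nu_t\,dt\Big)(X_{[\rho]})+\int_0^{3\rho}|\cL P_\rho w_t|(X_{[\rho]})\,dt.
$$
The first term is a martingale as $\rho$ decreases, and its mean is $\lesssim\|f\|_1$. So Doob's inequality applies to it. The second moments of the other term have a sum over $k$ which is at most
$$
3\int_0^\infty\sum_k2^{-k}\|\cL P_{2^{-k}}w_t\|_2^2\,dt\lesssim\int_0^\infty\|\nabla w_t\|_2^2\,dt\lesssim\|f\|_1.
$$
If $I=[k,k+1)$, then $b(z_I)$ has mean at most $1/4$. Because of the spectral gap, its variance is $\lesssim\int_{I^+}\|\nabla w_t\|_2^2\,dt$. Now \eqref{roots} follows from Chebyshev's inequality.

Let $F$ be the set of points $x$ for which there is a leaf $J$ with $u_t(x)\ge1$ for all $t\in J$. We use \eqref{roots}, Proposition \ref{prop:local} with $\lambda=1$ and $\delta=1/2$, and Lemma \ref{lem:energy}(c). This gives
$$
\mu(F)=\PP(X_1\in F)\lesssim\|f\|_1+\sum_{I\text{ root},\ |I|\ge r_0}\EE\big[p_1(z_I);\,b(z_I)\le1/2\big]\lesssim\|f\|_1.
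$$
As $r_0\to0$, the sets $F$ increase to a set containing $\{\sup_tu_t>1\}$. By homogeneity, the theorem holds for nonconstant, strictly positive polynomials. These are dense in the positive cone of $L^1(d\mu)$, and $P_t$ maps $L^1$ to $L^\infty$ uniformly in $t\ge t_0$, for each $t_0>0$. So the inequality extends to all $f\in L^1(d\mu)$, first for $\sup_{t\ge t_0}$ and then for the full supremum.

The proof of Theorem \ref{thm:main} is complete.

\section{Consequences}\label{sec:cons}

We first consider the semigroups $\mathcal T_t^{\ab}$ and $\mathbb T_t^{\ab}$ of \cite{NS}, associated with the trigonometric Jacobi polynomials and the Jacobi functions, respectively.

\begin{cor}
The maximal operator of $\mathcal T_t^{\ab}$ for $\ab\in[-1/2,\infty)^d$, and that of $\mathbb T_t^{\ab}$ for $\ab\in[1/2,\infty)^d$, are of weak type $(1,1)$ with an absolute constant.
\end{cor}

\begin{proof}
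After a change of variables, $\mathcal T_t^{\ab}$ is $T_t^{\ab}$ multiplied by a number in $(0,1]$. For $\ab\in[1/2,\infty)^d$, the comparison principle \cite[Corollary 3.6]{NS} shows that the kernel of
$\mathbb T_t^{\ab}$ is dominated by the one with all parameters equal to $-1/2$. For those parameters, the two semigroups coincide.
\end{proof}

Next, let $\ab\in[-1/2,\infty)^{\mathbb N}$. In $[-1,1]^{\mathbb N}$ we take the product $\mu$ of the normalized Jacobi measures, and the product $T_t$ of the Jacobi semigroups.

\begin{cor}
For $f\in L^1(d\mu)$, there is a version of $T_tf(x)$ which is continuous in $t>0$ for almost every $x$. It satisfies
$\mu\{\sup_t|T_tf|>\lambda\}\le C\|f\|_1/\lambda$, and $T_tf\to f$ almost everywhere as $t\to0$.
\end{cor}

\begin{proof}
Choose polynomials $f_n$ in finitely many variables with $\|f-f_n\|_1\le4^{-n}$. By Theorem \ref{thm:main} and the Borel--Cantelli lemma, $T_tf_n(x)$ converges uniformly in $t\ge0$ for almost every $x$.
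The limit has the stated properties.
\end{proof}

Finally, the uniformity in the parameters gives the other classical settings.

\begin{cor}
The inequality of Theorem \ref{thm:main} holds, with the same constant, for the Laguerre semigroup generated by
$$
\sum_{i=1}^dc_i\big(y_i\partial_i^2+(\alpha_i+1-y_i)\partial_i\big),\qquad c_i>0,\quad\alpha_i\ge-1/2,
$$
and its invariant measure. It also holds for the Ornstein--Uhlenbeck semigroup with Gaussian measure, and for the heat semigroup in $\R^d$.
\end{cor}

\begin{proof}
Put $\beta_i=c_iN$ and $x_i=1-2y_i/\beta_i$, and let $N\to\infty$. On polynomials of any given degree, $-N^{-1}J^{\ab}$ converges to the Laguerre operator. The normalized Jacobi measures converge to the
Laguerre measure in total variation, and their moments converge as well. So the inequality passes to the limit for polynomials $f$ and finite sets of times. The general case follows by density and monotone convergence. For the
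Ornstein--Uhlenbeck semigroup, take $\alpha_i=\beta_i=N$ and $x_i=y_i/\sqrt N$. If $\alpha_i=\beta_i=-1/2$, then $P_t$ is the Neumann heat semigroup of a cube, whose kernel dominates the Gauss--Weierstrass kernel.
Dilating the cube, we obtain the Euclidean case.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGL} D. Bakry, I. Gentil, M. Ledoux,
\emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.

\bibitem{Di} U. Dinger,
\emph{Weak type $(1,1)$ estimates of the maximal function for the Laguerre semigroup in finite dimensions},
Rev. Mat. Iberoamericana 8 (1992), 93--120.

\bibitem{EL} R. Eldan, J.R. Lee,
\emph{Regularization under diffusion and anticoncentration of the information content},
Duke Math. J. 167 (2018), 969--993.

\bibitem{Ha} R.S. Hamilton,
\emph{A matrix Harnack estimate for the heat equation}, Comm. Anal. Geom. 1 (1993), 113--126.

\bibitem{LD}
\emph{The Lebesgue differentiation theorem in infinite dimensions}, preprint 2026, arXiv:2612.15441.

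\bibitem{Le} J. Lehec,
\emph{Regularization in $L_1$ for the Ornstein--Uhlenbeck semigroup},
Ann. Fac. Sci. Toulouse Math. 25 (2016), 191--204.

\bibitem{LPP} R. Lyons, R. Pemantle, Y. Peres,
\emph{Conceptual proofs of $L\log L$ criteria for mean behavior of branching processes},
Ann. Probab. 23 (1995), 1125--1138.

\bibitem{Mu} B. Muckenhoupt,
\emph{Poisson integrals for Hermite and Laguerre expansions}, Trans. Amer. Math. Soc. 139 (1969), 231--242.

\bibitem{No} A. Nowak,
\emph{On the maximal operator of the hybrid Hermite-Laguerre-Jacobi semigroup}, preprint 2026, arXiv:2611.32492.

\bibitem{NS} A. Nowak, P. Sj\"ogren,
\emph{Sharp estimates of the Jacobi heat kernel}, Studia Math. 218 (2013), 219--244; arXiv:1111.3145.

\bibitem{Or} D. Ornstein,
\emph{On the pointwise behavior of iterates of a self-adjoint operator}, J. Math. Mech. 18 (1968/69), 473--477.

\bibitem{RP} L.C.G. Rogers, J.W. Pitman,
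\emph{Markov functions}, Ann. Probab. 9 (1981), 573--582.

\bibitem{Sj} P. Sj\"ogren,
\emph{On the maximal function for the Mehler kernel}, in: Harmonic analysis (Cortona, 1982),
Lecture Notes in Math. 992, Springer, 1983, 73--82.

\bibitem{SpS} D. Spector, C.B. Stockdale,
\emph{The weak-type $(1,1)$ bound for the Hardy--Littlewood maximal function is $O(\sqrt n\log n)$},
preprint 2026, arXiv:2609.05377.

\bibitem{St} E.M. Stein,
\emph{Topics in harmonic analysis related to the Littlewood--Paley theory},
Ann. of Math. Studies 63, Princeton Univ. Press, 1970.

\bibitem{SS} E.M. Stein, J.-O. Str\"omberg,
\emph{Behavior of maximal functions in $\R^n$ for large $n$}, Ark. Mat. 21 (1983), 259--269.

\end{thebibliography}

\end{document}
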